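\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RH}{\mathbb R H}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hull}{\operatorname{hull}}
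\newcommand{\pr}{\operatorname{pr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\mr}{\mathscr}
\newcommand{\one}{\mathbf 1}

\title{\Large\textbf{Closed hyperbolic manifolds \\ whose trace field is not totally real}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 4$, we construct infinitely many commensurability classes of cocompact lattices in $\PO(n,1)$ whose adjoint trace field is not totally real. These lattices are not pseudo-arithmetic, so two questions of Emery and Mila have a negative answer in every dimension. They come from an embedding theorem: a convex cocompact group that is defined over a suitable totally real field, and strictly dominates its Galois conjugate, is virtually contained in a cocompact lattice defined over the same field. To prove it, we replace the dominating map by a piecewise isometry compatible with Galois conjugation, and close up its cells inside arithmetic manifolds.
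\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The arithmeticity theorems of Margulis, Corlette and Gromov--Schoen turn the classification of lattices in a non-compact simple Lie group into number theory, unless the group is isogenous to $\PO(n,1)$ or $\mathrm{PU}(n,1)$. Some of the number theory survives in these cases. A lattice $\Gamma\subset\PO(n,1)$ with $n\geq4$ has an (adjoint) \emph{trace field}
\[
k(\Gamma)=\QQ(\tr\Ad\gamma\mid\gamma\in\Gamma)\subset\RR,
\]
which is a number field by local rigidity. By a theorem of Vinberg \cite{Vin}, $\Gamma$ lies in the rational points of a form of $\PO(n,1)$ over $k(\Gamma)$, its \emph{ambient group}, and both objects are commensurability invariants. A first step towards a classification is to decide which fields and which groups occur.

Emery and Mila \cite{EM} proposed an answer. They call $\Gamma$ \emph{pseudo-arithmetic} if its ambient group arises from that of an arithmetic lattice by a totally real multiquadratic extension of scalars. They prove that this holds for all manifolds glued from arithmetic pieces along totally geodesic hypersurfaces. They then ask whether every lattice in $\PO(n,1)$ with $n\geq4$ is pseudo-arithmetic, or at least has a totally real trace field \cite[Questions 1.8 and 1.10]{EM}. Kolpakov \cite{Kol} recently found three counterexamples among the non-compact Coxeter polytopes of dimension four. We know of no earlier counterexample that is cocompact or that has dimension at least five.

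This paper has two main results. The first is a general method of embedding convex cocompact groups in cocompact lattices (Theorem \ref{th:embedding}). The second is that this method yields closed hyperbolic manifolds whose trace field is not totally real, in every dimension $n\geq4$ (Theorem \ref{th:fields}).

Here is an outline of the method. Let $\Delta$ be a group of isometries of real hyperbolic space $\RH^n$, defined over a quadratic extension $K$ of a field $F$. We construct a piecewise isometry $\RH^n\to\RH^n$ that intertwines $\Delta$ with its Galois conjugate, and whose graph is defined over $F$. Each cell of this map spans a quadratic space over $F$, so the unbounded cells can be continued into closed arithmetic manifolds. The difficulty is that the dihedral angles are arbitrary, and that cutting an arithmetic manifold along the walls of a cell produces all the chambers of an arrangement, of which only one is wanted. We show that the unwanted chambers fit together into further piecewise isometries. A counting argument then matches all the pieces in a finite cover.

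\subsection{Lattices containing a given group}

All number fields are subfields of $\RR$. A quadratic space over a totally real field is \emph{admissible} if it has signature $(m,1)$ over $\RR$ for some $m\geq0$, and is positive definite under all other embeddings of the field.

\begin{definition}
An \emph{admissible triple} $(F,K,V)$ of dimension $n$ consists of a quadratic extension $F\subset K$ of totally real number fields with $F\neq\QQ$, and a quadratic space $V=V_F\otimes_FK$, where $V_F$ is admissible over $F$ of signature $(n,1)$.
\end{definition}

Write $\RR^{n,1}=V_F\otimes_F\RR$, denote its bilinear form by $\langle\ ,\ \rangle$, and let $\RH^n$ be one sheet of the hyperboloid $\langle z,z\rangle=-1$. The non-trivial automorphism $\sigma$ of $K/F$ acts on $V$ and on $\SO(V)$. Let $\SO^+(V)$ be the group of $\gamma\in\SO(V)$ such that both $\gamma$ and $\gamma^\sigma$ preserve $\RH^n$. We view it as a subgroup of $\PO(n,1)$ through the inclusion $V\subset\RR^{n,1}$.

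\begin{definition}\label{def:dominate}
A subgroup $\Delta\subset\SO^+(V)$ \emph{strictly dominates its conjugate} if there is a map $\varphi\colon\RH^n\to\RH^n$ with Lipschitz constant $\theta<1$ such that $\varphi(\delta z)=\delta^\sigma\varphi(z)$ for all $\delta\in\Delta$ and $z\in\RH^n$.
\end{definition}

\begin{theorem}\label{th:embedding}
Let $(F,K,V)$ be an admissible triple of dimension $n\geq2$. Let $\Delta\subset\SO^+(V)$ be an infinite, torsion-free, convex cocompact group that strictly dominates its conjugate. Then $\Delta$ has a subgroup $\Delta_0$ of finite index with the following property. For each subgroup $\Delta'\subset\Delta_0$ of finite index and each compact set $C\subset\Delta'\bs\RH^n$, there is a torsion-free cocompact lattice $\Gamma\subset\PO(n,1)$ with
\[
\Delta'\subset\Gamma\subset\SO^+(V),
\]
such that $C$ embeds in $\Gamma\bs\RH^n$.
\end{theorem}

\begin{example}\label{ex:hypersurface}
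Let $e\in V$ be a vector whose norm $\lambda=\langle e,e\rangle$ satisfies $\lambda>0$ and $\sigma(\lambda)<0$. Then $e^\perp$ is admissible over $K$. Let $\Delta$ be a torsion-free arithmetic lattice in $\SO(e^\perp)$ that preserves $\RH^n$. It is convex cocompact on $\RH^n$. Its conjugate fixes the timelike vector $e^\sigma$, so one can take $\varphi$ constant. Theorem \ref{th:embedding} gives a closed manifold containing a totally geodesic hypersurface that is arithmetic over $K$, and whose normal vector has a norm that is \emph{not} totally positive.
\end{example}

\subsection{Trace fields of the lattices}

The hypersurface of Example \ref{ex:hypersurface} also lies in an arithmetic manifold, with a normal vector of norm one. Gluing the two manifolds along it adjoins $\sqrt\lambda$ to the trace field.

\begin{theorem}\label{th:fields}
Let $n\geq4$, and let $K$ be a totally real number field of degree at least four.
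\begin{enumerate}
\item Let $\sigma$ be an automorphism of $K$ of order two. Let $\lambda\in K$ be negative under $\sigma$ and positive under all other embeddings of $K$. Then $K(\sqrt\lambda)$ is the trace field of a closed orientable hyperbolic $n$-manifold.
\item Suppose that $K$ is multiquadratic over $\QQ$, and let $\mu_1,\dots,\mu_s\in K$ be positive. There is a closed orientable hyperbolic $n$-manifold whose trace field $k$ contains $K(\sqrt{\mu_1},\dots,\sqrt{\mu_s})$, such that every real embedding of $k$ is the identity on $K$. Its ambient group is non-compact at every archimedean place of $k$.
\end{enumerate}
\end{theorem}

\begin{example}
By item 1, the field $\QQ\big(\sqrt{1-\sqrt2+\sqrt3}\big)$, which has degree eight and one complex place, is the trace field of a closed hyperbolic $n$-manifold for every $n\geq4$. By item 2, such a trace field can contain $\sqrt[4]{2}$, and the proportion of its embeddings that are real can be arbitrarily small.
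\end{example}

Item 1 provides infinitely many fields, none of them totally real. This gives:

\begin{corollary}\label{cor:main}
For every $n\geq4$, there are infinitely many commensurability classes of cocompact lattices in $\PO(n,1)$ whose trace field is not totally real. None of these lattices is pseudo-arithmetic.
\end{corollary}

By \cite{EM}, these lattices are not commensurable with any quasi-arithmetic lattice, nor with those of Gromov--Piatetski-Shapiro \cite{GPS}, Agol \cite{Agol}, Belolipetsky--Thomson \cite{BT}, Raimbault \cite{Rai}, Gelander--Levit \cite{GL} or Mila \cite{Mila}. They are not commensurable with the lattices of de Gaay Fortman \cite{GF} either, see Remark \ref{rem:GF}.

The hypothesis $F\neq\QQ$ makes the arithmetic manifolds that we use compact, and we do not treat manifolds with cusps. Our manifolds are still assembled from parts of arithmetic ones, so they do not settle \cite[Question 0.4]{GPS}. Their trace fields are generated by square roots of totally real numbers, which suggests the following.

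\begin{question}
Is there, for every $n\geq4$, a lattice in $\PO(n,1)$ whose trace field contains $\sqrt[3]2$?
\end{question}

\subsection{Origins of the method}

Our starting point is \cite{GF}, where real forms of a complex ball are glued along orthogonal walls to form a real hyperbolic orbifold. We glue $F$-forms of $V$ inside $\RH^n\times\RH^n$ instead, and the walls meet at arbitrary angles.

The modification of piecewise isometries in Section \ref{sec:brehm} is due to Brehm \cite{Brehm}, see also \cite{AT}. What we add is that it preserves a balancing condition. Strict domination is studied by Gu\'eritaud and Kassel \cite{GK}. Describing non-positive sets of isotropic vectors as Lipschitz graphs is standard in pseudo-Riemannian geometry, compare \cite{DGK}. Section \ref{sec:closing} proceeds stratum by stratum, in the spirit of hyperbolization \cite{CD}, and relies on the virtual retractions of Bergeron, Haglund and Wise \cite{BHW}. The idea of taking all possible matchings at once comes from proofs of Leighton's graph covering theorem \cite{Lei,Woo}. The last step is the interbreeding of \cite{GPS}, whose effect on trace fields was determined by Mila \cite{Mila}.

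\section{Rational origamis}\label{sec:origami}

This section introduces the piecewise isometries that we use, and proves that each of them is part of a balanced family. Until the end of Section \ref{sec:structure}, we fix an admissible triple $(F,K,V)$ of dimension $n\geq2$.

\subsection{Origamis and flats}

\begin{notation}
Put $W=V\otimes_F\RR$. The map $v\mapsto(v,v^\sigma)$ identifies $W$ with $\RR^{n,1}\oplus\RR^{n,1}$, on which $\gamma\in\SO^+(V)$ acts as $(\gamma,\gamma^\sigma)$. Let $\pr$ be the first projection, and let
\[
X=\RH^n\times\RH^n\subset W.
\]
A \emph{cone} is a subset of $W$ stable under non-negative scalars. The vectors of $V$ are called \emph{rational}. A \emph{rational subspace} (resp.\ \emph{rational cone}) is the set of real (resp.\ non-negative) linear combinations of finitely many rational vectors. For $w\in W$, let $\hull(w)$ be the smallest rational subspace containing $w$. We call $w$ \emph{generic} in $\hull(w)$. The generic vectors of a rational subspace are dense in it.
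\end{notation}

Write $K=F(\sqrt d)$, and define a symmetric bilinear form on $W$ by
\[
B\big((z,z'),(u,u')\big)=\big(\langle z,u\rangle-\langle z',u'\rangle\big)/\sqrt d .
\]
It is $F$-valued on $V$ and vanishes on the diagonal $V_F\otimes_F\RR$. Thus it is split over $F$, and rational isotropic vectors are dense among the isotropic vectors. In Sections \ref{sec:origami} and \ref{sec:equivariant}, the word ``isotropic'' and the symbol $\perp$ refer to $B$. Fix an orthogonal decomposition $W=W^+\oplus W^-$ into rational subspaces of dimension $n+1$, so that $B(w,w)=|w^+|^2-|w^-|^2$ for Euclidean norms on $W^\pm$.

\begin{definition}
A cone $g$ is \emph{non-positive} if $B(w,w)=0$ and $B(w,w')\leq0$ for all $w,w'\in g$. An \emph{origami} is a non-positive cone which is a finite union of rational cones and projects onto $W^+$.
\end{definition}

For isotropic vectors, $B(w-w',w-w')=-2B(w,w')$. Hence a cone is non-positive if and only if it is the graph of a norm-preserving $1$-Lipschitz map from a cone in $W^+$ to $W^-$. In particular, an origami is maximal among non-positive cones. By invariance of domain, a non-positive cone projects onto $W^+$ if and only if its space of rays is homeomorphic to $S^n$. Therefore $\SO^+(V)$ permutes the origamis.

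\begin{lemma}\label{lem:graph}
Let $g$ be a non-positive cone such that $g\cap X$ is closed and non-empty, and such that $g$ agrees with an origami near each point of $g\cap X$. Then $\pr\colon g\cap X\to\RH^n$ is a homeomorphism.
\end{lemma}

\begin{proof}
On $X$ we have $\sqrt d\,B((z,z'),(u,u'))=\cosh\dist(z',u')-\cosh\dist(z,u)$. So $g\cap X$ is the graph of a $1$-Lipschitz map on a closed subset of $\RH^n$. As $X$ is identified with an open subset of the space of isotropic rays, $g\cap X$ is an $n$-manifold. By invariance of domain, its projection is also open.
\end{proof}

A \emph{flat} is a rational subspace $D\subset W$ that meets $X$ and on which $B$ vanishes. We put $H_D=D\cap X$.

\begin{lemma}\label{lem:flat}
Let $D$ be a flat. Then $(D\cap V,\langle\ ,\ \rangle)$ is an admissible quadratic space over $F$, and $H_D$ is a sheet of its hyperboloid. Each element of $\SO(D\cap V)$ that preserves $H_D$ extends to an element of $\SO^+(V)$ which is the identity on the orthogonal complement of $D\cap V$ for $\langle\ ,\ \rangle$.
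\end{lemma}

\begin{proof}
The form is $F$-valued on $D\cap V$ because $B$ vanishes there. It is positive definite under the non-identity embeddings of $F$, since these extend to real embeddings of $K$ at which $V$ is positive definite. As $F\neq\QQ$, it is non-degenerate. Therefore $(D\cap V)\otimes_FK$ embeds in $V$ as a non-degenerate subspace, and both projections $D\to\RR^{n,1}$ are isometric embeddings. Since $D$ meets $X$, the assertions follow.
\end{proof}

\subsection{Brehm's modification}\label{sec:brehm}

Let $g$ be an origami and let $x\neq0$ be a rational isotropic vector. Define
\[
\ol g=(g\cap x^\perp)+\RR x,\qquad
g^x=\{w\in g\mid B(w,x)\leq0\}\cup\big((g\cap x^\perp)+\RR_{\geq0}x\big).
\]
For $p\in W^+$, put $\beta(p)=B(w,x)$, where $w$ is the point of $g$ over $p$.

\begin{lemma}\label{lem:brehm}
The cones $\ol g$, $g^x$ and $g^{-x}$ are origamis. Over $\{\beta\leq0\}$ one has $g^x=g$ and $g^{-x}=\ol g$, and over $\{\beta\geq0\}$ one has $g^x=\ol g$ and $g^{-x}=g$. Each line $w+\RR x\subset x^\perp$ meets $g$ in a closed interval, possibly empty.
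\end{lemma}

\begin{proof}
The three cones are finite unions of rational cones, and they are non-positive by bilinearity. Lift a line $t\mapsto p+tx^+$ to a polygonal path in $g$ with finitely many edges, each contained in a rational cone in $g$. The form $B$ vanishes on the span of such a cone. So the velocity $v$ along an edge is isotropic and orthogonal to the edge, and $v^+=x^+$. By the Cauchy--Schwarz inequality, the slope $B(v,x)$ of $\beta$ is positive unless $v=x$, in which case $\beta$ vanishes on the edge. Hence $\beta$ is non-decreasing on the line, its zero set is a non-empty closed interval, and over this interval the path is parallel to $x$. This gives all the assertions.
\end{proof}

\subsection{Balanced sums}

The \emph{tangent cone} of $g$ at $w\in W$ is
\[
T_wg=\{v\in W\mid w+\eps v\in g\text{ for all small }\eps>0\}.
\]
If $g$ is an origami and $w\in g$, then $T_wg$ is the graph of a directional derivative, and it is again an origami. An origami has only finitely many tangent cones. We work in the free abelian group on the set of origamis, and count the empty set as $0$. The operations $T_w$, $g\mapsto g^x$ and $g\mapsto\ol g$ are extended additively.

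\begin{definition}
A finite sum $\Sigma$ of origamis with positive coefficients is \emph{balanced} if $T_w\Sigma$ depends only on $\hull(w)$, for $w\in W$. We then write $T_w\Sigma=\Sigma_{\hull(w)}$.
\end{definition}

\begin{proposition}\label{prop:balanced}
If $\Sigma$ is balanced and $x\neq0$ is rational and isotropic, then $\Sigma^x+\Sigma^{-x}$ is balanced.
\end{proposition}

\begin{proof}
For an origami $g$ and a point $w\in g\cap x^\perp$, we have
\begin{equation}\label{eq:commute}
T_w(g^{\pm x})=(T_wg)^{\pm x},\qquad T_w\ol g=\ol{T_wg}.
\end{equation}
Indeed, the inclusions $\supset$ follow from the definitions, and all these cones are origamis.

We first show that $\ol\Sigma$ is balanced. If $w\notin x^\perp$, then $T_w\ol\Sigma=0$. Let $w\in x^\perp$. For an origami $g$, the set $I=\{t\in\RR\mid w+tx\in g\}$ is a closed interval, which is empty exactly when $w\notin\ol g$. By \eqref{eq:commute} and the invariance of $\ol g$ under $\RR x$, we have $\ol{T_{w+tx}g}=\one_I(t)\cdot T_w\ol g$. A non-empty closed interval satisfies $\one_I(+\infty)+\sum_t(\one_I(t)-\one_I(t+0))=1$. Consequently, the step function $\Phi(t)=\ol{T_{w+tx}\Sigma}$ satisfies
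\[
T_w\ol\Sigma=\Phi(+\infty)+\sum_{t\in\RR}\big(\Phi(t)-\Phi(t+0)\big).
\]
Put $D=\hull(w)+\RR x$. For each $t$ we have $\hull(w+tx)+\RR x=D$. So $\hull(w+tx)$ is either $D$ or a rational complement $E$ of $\RR x$ in $D$. Each such $E$ meets the line $w+\RR x$ exactly once, and is the hull of the point of intersection. As there are only countably many $E$, we have $\Phi(t+0)=\Phi(+\infty)=\ol{\Sigma_D}$ for all $t$. Thus
\[
T_w\ol\Sigma=\ol{\Sigma_D}+\sum_E\big(\ol{\Sigma_E}-\ol{\Sigma_D}\big),
\]
which depends only on $\hull(w)$.

Next, if $w\notin g\cap x^\perp$, then $T_w(g^x+g^{-x})=T_wg+T_w\ol g$ by Lemma \ref{lem:brehm}. Indeed, either $\beta(w^+)\neq0$, or $w$ lies on none of the four origamis. Combining this with \eqref{eq:commute}, we obtain
\[
T_w(\Sigma^x+\Sigma^{-x})=T_w\ol\Sigma+
\begin{cases}
T_w\Sigma&\text{if }w\notin x^\perp,\\
(T_w\Sigma)^x+(T_w\Sigma)^{-x}-\ol{T_w\Sigma}&\text{if }w\in x^\perp.
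\end{cases}
\]
The right hand side depends only on $\hull(w)$.
\end{proof}

\begin{theorem}\label{th:complement}
Every non-positive finite union of rational cones is contained in an origami. Every origami occurs in a balanced sum.
\end{theorem}

\begin{proof}
Let $R$ be such a union, and let $x_1,\dots,x_r$ be non-zero rational generators of its cones. The diagonal $g_0=V_F\otimes_F\RR$ is an origami and is balanced by itself. Put $g_j=(g_{j-1})^{x_j}$. By Proposition \ref{prop:balanced}, $g_r$ occurs in a balanced sum. We have $x_j\in g_j$, and the later modifications retain $x_j$ because $B(x_j,x_i)\leq0$ for all $i$. So $g_r$ contains all the $x_j$. It follows that $g_r\cup R$ is non-positive, and $R\subset g_r$ by maximality. If $R$ is an origami, then $R=g_r$.
\end{proof}

\section{Equivariant origamis}\label{sec:equivariant}

Let $\Delta$ be as in Theorem \ref{th:embedding}, with $\varphi$ and $\theta$ as in Definition \ref{def:dominate}. We replace the graph of $\varphi$ by an invariant cone that is locally an origami, and then balance this cone. The group $\Delta$ is finitely generated and linear, hence residually finite.

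\subsection{Dynamics}

Let $\Lambda\subset\RR^{n,1}$ be the set of non-zero future null vectors that represent limit points of $\Delta$. Define
\[
\Omega=\{(z,z')\in W\mid\langle z,\xi\rangle<0\text{ for all }\xi\in\Lambda\}.
\]
This set is open and $\Delta$-invariant. It contains $X$ and is disjoint from $-X$.

\begin{lemma}\label{lem:dynamics}
Let $A\subset\Omega\cup\{0\}$ be a closed cone. For all but finitely many $\delta\in\Delta$, one has $B(w,\delta w')<0$ for all non-zero $w,w'\in A$. In particular, for a flat $D$ and a point $w\in X$, only finitely many $\delta\in\Delta$ satisfy $\delta w\in D$.
\end{lemma}

\begin{proof}
Let $\delta_j\in\Delta$ be distinct, and let $o\in\RH^n$. The operator norm $\|\delta_j\|$ on $\RR^{n,1}$ is comparable to $e^{\dist(o,\delta_jo)}$ and tends to infinity. Domination gives $\|\delta_j^\sigma\|=O(\|\delta_j\|^\theta)$. By the Cartan decomposition, a subsequence of $\delta_j/\|\delta_j\|$ converges to a map $u\mapsto-\langle u,\xi_-\rangle\xi_+$ with $\xi_\pm\in\Lambda$. Along this subsequence,
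\[
\sqrt d\,B\big((z,z'),\delta_j(u,u')\big)/\|\delta_j\|\longrightarrow-\langle u,\xi_-\rangle\langle z,\xi_+\rangle<0,
\]
uniformly on unit vectors of $A$. This proves the first assertion. For the second, note that $B(\delta w,\delta'w)=0$ if both $\delta w$ and $\delta'w$ lie in $D$.
\end{proof}

Since $\Delta$ is torsion-free, it follows that $\Delta$ acts freely on the set of flats, and freely and properly on the space of isotropic rays in $\Omega$.

\subsection{An invariant cone}

\begin{proposition}\label{prop:invariant}
There are a subgroup $\Delta_1\subset\Delta$ of finite index and a $\Delta_1$-invariant non-positive cone $f\subset\Omega\cup\{0\}$ with the following properties.
\begin{enumerate}
\item The cone $f$ is the union of finitely many $\Delta_1$-orbits of rational cones, and these cones form a locally finite family in $\Omega$.
\item There are origamis $g_1,\dots,g_m$ such that, near each of its non-zero points, $f$ agrees with some $\delta g_j$, where $\delta\in\Delta$.
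\item The map $\pr\colon f\cap X\to\RH^n$ is a homeomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a model.} Let $\mr S$ be the union of the rays through the points $(z,\pm\varphi(z))$ for $z\in\RH^n$, and through the points $(\xi,0)$ for $\xi$ a future null vector. Since $\|\varphi(z)\|=O(\|z\|^\theta)$, the space of these rays is $\Delta$-equivariantly homeomorphic to the double of the closed ball $\ol{\RH^n}$, which is an $n$-sphere. The rays are isotropic. As $\theta<1$, the form $B$ is negative on any two distinct ones. So $\mr S$ is the graph of a $1$-Lipschitz map $W^+\to W^-$, and the rays of $\mr S$ outside $\Omega$ are exactly those of $\Lambda\times\{0\}$. By convex cocompactness, $\Delta$ acts cocompactly on the rays of $\mr S\cap\Omega$.

We can therefore choose a finite union $Q^+\subset W^+$ of rational cones such that $Q=Q^+\times W^-$ misses $\Lambda\times\{0\}$, and such that the translates of $\inte Q$ cover $\mr S\cap\Omega$. Choose a closed cone $A$, whose rays form a neighbourhood of those of $\mr S\cap Q$, such that
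\begin{equation}\label{eq:A}
A-\{0\}\subset\Omega\cap\bigcup_{\delta\in\Delta}\delta\inte Q .
\end{equation}
Let $\Theta\subset\Delta$ be the finite set of exceptions in Lemma \ref{lem:dynamics} for this cone $A$. It contains $1$.

\emph{Step 2: a rational net.} Choose finitely many rays of $\mr S$ in the interior of $A$, in distinct $\Delta$-orbits, such that each ray of $\mr S\cap Q$ is very close to one of them and one of them meets $X$. Perturb them slightly to rational isotropic rays, and let $\mr N\subset A$ be their union. The cone $\Delta\mr N$ is non-positive. Indeed, only the inequalities between $\mr N$ and $\delta\mr N$ for $\delta\in\Theta$ need checking, and for distinct rays these were strict before the perturbation. Two $1$-Lipschitz maps that are close on a fine net are uniformly close. So if the net is fine enough and the perturbation small enough, then
\begin{equation}\label{eq:net}
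g\cap Q\subset A\quad\text{for every origami }g\supset\mr N.
\end{equation}

\emph{Step 3: extension.} Let $\Delta_1\subset\Delta$ be a normal subgroup of finite index with $\Delta_1\cap\Theta=\{1\}$, and let $\delta_1,\dots,\delta_m$ represent its cosets. We choose origamis $g_j\supset\mr N$ inductively, in such a way that
\[
f^{(j)}=\Delta\mr N\cup\bigcup_{i\leq j}\Delta_1\delta_i(g_i\cap Q)
\]
is non-positive. By \eqref{eq:net}, we can write $\delta_j^{-1}f^{(j-1)}=\bigcup_{\delta\in\Delta}\delta R_\delta$, where each $R_\delta$ is a finite union of rational cones with $\mr N\subset R_\delta\subset A$. By Theorem \ref{th:complement}, there is an origami $g_j$ containing $\bigcup_{\delta\in\Theta}\delta R_\delta$. Then $g_j\cap Q\subset A$. So $B\leq0$ between $g_j\cap Q$ and $\delta R_\delta$ for all $\delta\in\Delta$, and between $g_j\cap Q$ and $\delta(g_j\cap Q)$ for all $\delta\in\Delta_1$. Hence $f^{(j)}$ is non-positive.

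Put $f=f^{(m)}$. Item 1 holds by construction and Lemma \ref{lem:dynamics}. For $\delta\in\Delta_1\delta_j$, the cone $\delta^{-1}f$ projects injectively to $W^+$ and contains $g_j\cap Q$, which projects onto $Q^+$. Hence $f\cap\delta Q=\delta g_j\cap\delta Q$. As $f\subset\Delta A$, item 2 follows from \eqref{eq:A}. Item 3 follows from Lemma \ref{lem:graph}, because $\mr N$ meets $X$.
\end{proof}

\subsection{Balancing the invariant cone}

\begin{proposition}\label{prop:equivariantbalance}
There are origamis $h_1,\dots,h_l$ such that, for $w\in X$, the sum
\begin{equation}\label{eq:total}
T_wf+\sum_{j=1}^l\sum_{\delta\in\Delta_1}T_w(\delta h_j)
\end{equation}
is finite and depends only on $\hull(w)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dynamics}, a point of $X$ lies in only finitely many translates of a given origami. So all the sums below are finite.

For an origami $c$, put $f_c=\{x\in f-\{0\}\mid T_xf=c\}$. If $x,x'\in f_c$, then $\pm x$ and $x'$ lie in $c$, so that $B(x,x')=0$. By Lemma \ref{lem:dynamics} and Proposition \ref{prop:invariant}, the rays of $f_c$ lie in a compact set of rays of $f$. For the same reasons, the origamis $c$ with $f_c\neq\emptyset$ form finitely many free $\Delta_1$-orbits. The tangent cone of an origami is constant on the relatively open faces of a suitable hyperplane arrangement. Hence, away from $0$, the function $\one_{f_c}$ is an integral combination of indicator functions of finitely many pointed polyhedral cones $G\subset f$.

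Let $\chi$ be the additive Euler characteristic of polyhedral sets of rays, which equals $1$ on non-empty compact convex polytopes. For a pointed polyhedral cone $G$ and $w\notin-G$, we have the Brianchon--Gram relation
\begin{equation}\label{eq:BG}
\one_G(w)=\chi\{x\mid x+\eps w\in G\text{ for all small }\eps>0\}.
\end{equation}
Indeed, the set on the right consists of all rays of $G$ if $w\in G$, and it is empty if $w$ is not in the span of $G$. Otherwise, it is the complement in $G$ of the facets visible from $w$, and these facets form a closed ball.

A point $w\in X$ is not in $-f$. By linearity, \eqref{eq:BG} therefore holds with any $f_{c'}$ in place of $G$. For $x\in f-\{0\}$ and small $\eps>0$, we have $T_{x+\eps w}f=T_w(T_xf)$. So $\one_{f_{c'}}(w)$ is the sum of $\chi(f_c)$ over the origamis $c$ with $T_wc=c'$. In other words,
\[
T_wf=\sum_c\chi(f_c)\,T_wc=\sum_i n_i\sum_{\delta\in\Delta_1}T_w(\delta c_i),
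\]
where the $c_i$ represent the orbits and $n_i=\chi(f_{c_i})$. By Theorem \ref{th:complement}, $c_i$ occurs in a balanced sum $\Sigma_i$. The sum $\sum_i(|n_i|\Sigma_i-n_ic_i)$ has non-negative coefficients; write it as $h_1+\dots+h_l$. Then \eqref{eq:total} equals $\sum_{i,\delta}|n_i|\,T_w(\delta\Sigma_i)$, and each $\delta\Sigma_i$ is balanced.
\end{proof}

\section{Closing up a system of flats}\label{sec:closing}

In this section, we turn a union of hyperbolic spaces into a union of closed arithmetic manifolds. We then show that balanced local data on the first space extend to a finite cover of the second. Origamis play no role here.

\subsection{Systems of flats and their realizations}

\begin{definition}
A \emph{system of flats} is a partially ordered set $\mr P$, in which each element is comparable with only finitely many others, together with the following data. For $a\in\mr P$, we are given an admissible quadratic space $D_a$ over $F$ and a sheet $H_a$ of its hyperboloid. For $a\leq b$, we are given an isometric embedding $D_a\subset D_b$ with $H_a\subset H_b$, and these embeddings are compatible with composition. For $a,a'\leq b$, we require:
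\begin{enumerate}
\item if $D_a\subset D_{a'}$, then $a\leq a'$;
\item if $H_a\cap H_{a'}\neq\emptyset$, then $D_a\cap D_{a'}=D_c$ for some $c\leq b$.
\end{enumerate}
\end{definition}

For $a\leq b$, let $N_{ab}$ be the orthogonal complement of $D_a$ in $D_b\otimes_F\RR$. We identify $H_a\times N_{ab}$ with $H_b$ by means of
\[
\exp(y,v)=\sqrt{1+\langle v,v\rangle}\;y+v.
\]
Let $N_a$ be the cone obtained by gluing the spaces $N_{ab}$, for $b\geq a$, along their inclusions. It is the disjoint union of the sets $N^\circ_{ab}=N_{ab}-\bigcup_{a\leq c<b}N_{ac}$.

For the rest of this section, $\mr P$ is finite. We need the following result.

\begin{theorem}[Bergeron--Haglund--Wise]\label{th:BHW}
Let $D$ be an admissible quadratic space over a totally real field other than $\QQ$, with hyperbolic space $H$. Every arithmetic lattice in $\SO(D)$ has a torsion-free subgroup $L$ of finite index, preserving $H$, with the following property. For each convex cocompact subgroup $G\subset L$ and each compact set $C\subset G\bs H$, there is a subgroup $G'\subset L$ of finite index which contains $G$, retracts onto $G$, and is such that $C$ embeds in the closed manifold $G'\bs H$.
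\end{theorem}

\begin{proof}
This is clear if $\dim H\leq1$. In general, see \cite{BHW} for the retraction. Alternatively, the lattice is virtually compact special by \cite{HW12}, and quasiconvex subgroups of hyperbolic compact special groups are virtual retracts by \cite[\S\S6--7]{HW08}. A retract of a residually finite group is separable, so one can shrink $G'$ until $C$ embeds \cite{Scott}.
\end{proof}

This property of $L$ passes to subgroups of finite index. By descending induction on $\mr P$, we choose such lattices $L_a\subset\SO(D_a)$ with $L_a\subset L_b$ for $a\leq b$. Here $L_a$ acts trivially on $N_{ab}$.

Let $\ol H_a$ be the union of $H_a$ and its sphere at infinity. An \emph{$a$-manifold} is a compact connected manifold $\ol Z$ with an atlas of charts onto open subsets of $\ol H_a$, whose transition maps lie in $L_a$. Write $\partial Z$ for its set of ideal points, and put $Z=\ol Z-\partial Z$. Finitely many embedded half-spaces cover a neighbourhood of $\partial Z$. Hence $Z$ is complete, and its convex core, which avoids these half-spaces, is compact. So $Z=G\bs H_a$ for a convex cocompact group $G\subset L_a$, and $\ol Z$ is the usual conformal compactification of $Z$.

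\begin{definition}\label{def:realization}
A \emph{realization} of $\mr P$ is a family of $a$-manifolds $\ol Z_a$, for $a\in\mr P$, with compatible embeddings $\ol Z_a\subset\ol Z_b$ for $a\leq b$, such that:
\begin{enumerate}
\item near each point, $\ol Z_a\subset\ol Z_b$ is given in suitable charts by $\ol H_a\subset\ol H_b$;
\item for $a,a'\leq b$, each point of $\ol Z_a\cap\ol Z_{a'}$ lies in some $\ol Z_c$ with $c\leq a$ and $c\leq a'$.
\end{enumerate}
We refer to a realization by the space $Y=\bigcup_aZ_a$ obtained by gluing along these embeddings. It is the disjoint union of the \emph{strata} $S_a=Z_a-\bigcup_{c<a}Z_c$.
\end{definition}

The balls $\ol H_a$ form a realization $Y_0$. To check condition 2 at an ideal point, note that $D_a\cap D_{a'}$ is anisotropic over $F$, hence non-degenerate. So if its real span contains a non-zero null vector, it also contains a timelike one.

Let $Y$ be any realization. Two pairs of charts as in condition 1 differ by elements of $L_a$ and $L_b$ that agree at a point of $H_a$. These elements are equal, since $L_b$ acts freely. Hence there is a well-defined map
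\[
\exp\colon Z_a\times N_a\longrightarrow Y.
\]
For $y\in S_a$, it identifies a neighbourhood of $(y,0)$ with a neighbourhood of $y$, and there it sends $Z_a\times N_{ab}^\circ$ into $S_b$. For $v\in N_{ab}$ and $u\in N_b$, we have
\begin{equation}\label{eq:exp}
\exp(\exp(y,v),u)=\exp\big(y,\sqrt{1+\langle u,u\rangle}\,v+u\big).
\end{equation}

\subsection{Closing up one stratum}

Let $Y$ be a realization and let $Y^*\subset Y$ be compact. Let $a\in\mr P$ be such that $Z_c$ is compact for all $c<a$, while $Z_a=G\bs H_a$ is not compact. For $b\geq a$, let $\ol T_b$ be the conformal compactification of $G\bs H_b=Z_a\times N_{ab}$, and let $p_b\colon\ol T_b\to\ol Z_a$ be the orthogonal projection. Its fibres are closed balls $\ol N_{ab}$ over $Z_a$, and points over $\partial Z_a$.

\begin{lemma}\label{lem:tube}
There is a compact set $C_0\subset Z_a$ such that, for each $b\geq a$, the map $\exp$ extends to an open embedding $p_b^{-1}(\ol Z_a-C_0)\to\ol Z_b$ compatible with the charts, whose image misses $Y^*$. Under this embedding, the preimage of $\ol Z_c$ for $c\leq b$ is $p_c^{-1}(\ol Z_a-C_0)$ if $c\geq a$, and is empty otherwise.
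\end{lemma}

\begin{proof}
As $C_0$ grows, the sets $p_b^{-1}(\ol Z_a-C_0)$ run through a basis of neighbourhoods of $\partial Z_a$ in $\ol T_b$. So it suffices to prove the assertions on some neighbourhood of $\partial Z_a$. There, $\exp$ extends to a local isomorphism by condition 1 of Definition \ref{def:realization}. This map is injective on the compact set $\partial Z_a$, hence on a neighbourhood of it.

If $a\leq c\leq b$, a neighbourhood of $\partial Z_a$ in $\ol T_c$ is mapped onto one in $\ol Z_c$. The rest of $\ol Z_c$ stays away from $\partial Z_a$. If $c\not\geq a$, a point of $\ol Z_c\cap\ol Z_a$ lies in some $\ol Z_{c'}$ with $c'<a$, and $\ol Z_{c'}$ has no ideal points. So $\ol Z_c$ misses $\partial Z_a$, as does $Y^*$. It remains to shrink the neighbourhood.
\end{proof}

\begin{construction}\label{con:surgery}
Let $C\subset Z_a$ be a closed metric neighbourhood of the convex core (of a point, if $G$ is trivial) that contains $C_0$ in its interior. Then $\pi_1(C)=G$. By Theorem \ref{th:BHW}, there is a subgroup $G'\subset L_a$ of finite index which retracts onto $G$, such that a neighbourhood of $C$ embeds in the closed manifold $Z'_a=G'\bs H_a$. Put
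\[
E=Z_a-\inte C,\qquad E'=Z'_a-\inte C.
\]
For $b\geq a$, remove $p_b^{-1}(\ol Z_a-C)$ from $\ol Z_b$, and glue in $E'\times\ol N_{ab}$ along $\partial C\times\ol N_{ab}$. Call the result $\ol Z'_b$. For $b\not\geq a$, put $\ol Z'_b=\ol Z_b$.
\end{construction}

The inserted piece has charts in $\ol H_b$ with transition maps in $G'\subset L_b$, and they match the old charts near the seam. The space $\ol Z'_b$ is compact. It is connected, because each component of either piece is joined to $C$ through the seam. So it is a $b$-manifold. By Lemma \ref{lem:tube}, the $\ol Z'_b$ form a realization
\[
Y'=\big(Y-\inte E\times N_a\big)\cup\big(E'\times N_a\big).
\]
It contains a neighbourhood of $Y^*$, with the same charts as before.

Now fix a compact set $Y^*\subset Y_0$. Number the elements $a_1,\dots,a_q$ of $\mr P$ by non-decreasing dimension. We obtain realizations
\begin{equation}\label{eq:tower}
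Y_0,\ Y_1,\ \dots,\ Y_q,
\end{equation}
where $Y_i$ results from $Y_{i-1}$ by Construction \ref{con:surgery} for $a=a_i$. If $Z_{a_i}$ is already compact, we put $Y_i=Y_{i-1}$. Each $Y_i$ contains $Y^*$, and $Y_q$ is compact.

\subsection{Extending balanced colourings}

A finite covering $\wh Y\to Y$ of a realization, not necessarily connected, inherits strata and maps $\exp$. A \emph{colouring} of $\wh Y$ is a map $s$ from $\wh Y$ to a finite set that is locally constant on each stratum. Its \emph{germ} at a point $y$ over $S_a$ is the function on $N_a$ given by
\[
s_y(v)=s(\exp(y,\eps v))\quad\text{for small }\eps>0.
\]
The germ is locally constant along the stratum, and it determines $s$ near $y$. More precisely, \eqref{eq:exp} shows that for $v\in N_{ab}^\circ$ and small $\eps'>0$, the germ of $s$ at $\exp(y,\eps'v)$ is
\begin{equation}\label{eq:germ}
N_b\ni u\longmapsto s_y(v+\eps u)\quad\text{for small }\eps>0.
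\end{equation}

\begin{definition}
A family $s_1,\dots,s_m$ of colourings of $Y_0$ is \emph{balanced} if, for each $a\in\mr P$, the multiset of their germs at $y\in S_a$ does not depend on $y$.
\end{definition}

\begin{proposition}\label{prop:colouring}
Let $0\leq i\leq q$, and let $s_1,\dots,s_m$ be a balanced family of colourings of $Y_0$. Then there is a finite covering of $Y_i$ with a colouring $s$ such that:
\begin{enumerate}
\item every germ of $s$ is a germ of one of the $s_j$;
\item over $Y^*$, the covering has a continuous section along which $s=s_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $i$, for all balanced families at once. For $i=0$, take $Y_0$ and $s_1$. Let $i>0$ and $a=a_i$. We may assume that $Y_i\neq Y_{i-1}$, and we use the notation of Construction \ref{con:surgery}.

\emph{Step 1: a larger family.} Let $\gamma_1,\dots,\gamma_m$ be the germs of the family along $S_a\subset Y_0$, listed with multiplicity. Consider all pairs $(\rho,\pi)$, where $\rho$ belongs to the symmetric group $\mathfrak S_m$ and $\pi\colon S_a\to\mathfrak S_m$ is locally constant, such that
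\[
(s_{\rho(\pi(y)(j))})_y=\gamma_j\quad\text{for all }y\in S_a\text{ and all }j.
\]
Given $\rho$, one chooses the values of $\pi$ independently on the finitely many components of $S_a$. On each component, the value ranges over a coset of the stabilizer of $(\gamma_1,\dots,\gamma_m)$. Extend $\pi$ by a constant symbol outside $S_a$, and define colourings
\[
t_{\rho,\pi}=(s_{\rho(1)},\dots,s_{\rho(m)},\pi)
\]
of $Y_0$. We claim that they form a balanced family.

Let $y\in S_c$ and fix $\rho$. The germ of $t_{\rho,\pi}$ at $y$ consists of the tuple $\tau=((s_{\rho(1)})_y,\dots,(s_{\rho(m)})_y)$ and the germ of $\pi$. The latter is constant unless $c\leq a$. If $c\leq a$, it records one value of $\pi$ for each component of $N_{ca}^\circ$. Distinct components of $N^\circ_{ca}$ lead into distinct components of $S_a$, because they are separated by a hyperplane $H_{a'}\subset H_a$ with $a'<a$. By \eqref{eq:germ}, the tuple $\tau$ determines the permitted values of $\pi$ on these components. The number of ways to complete $\pi$ on the other components depends only on $c$. Hence, as $\pi$ varies, the multiset of germs at $y$ depends only on $c$ and $\tau$. As $\rho$ varies, the multiset of tuples $\tau$ depends only on $c$, since the $s_j$ are balanced. This proves the claim.

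\emph{Step 2: the induction hypothesis.} Order the new family so that its first member has $\rho=\mathrm{id}$. By induction, we obtain a finite covering $\wh Y\to Y_{i-1}$ with a colouring $(t^1,\dots,t^m,\pi)$, and a section over $Y^*$ along which $t^1=s_1$. Every germ of each $t^j$ is a germ of the original family, and
\begin{equation}\label{eq:sorted}
(t^{\pi(y)(j)})_y=\gamma_j\quad\text{for all }y\in\wh Y\text{ over }S_a.
\end{equation}
Let $\wh C$ and $\wh E$ be the preimages of $C$ and $E$. Since $N_a$ is contractible, the preimage of $E\times N_a$ is $\wh E\times N_a$. Each open ray of $N_a$ lies in a single stratum. Therefore $t^j(y,v)=(t^j)_y(v)$ on $\wh E\times N_a$, and also on a neighbourhood of this set.

\emph{Step 3: regluing.} The covering $\wh C\to C$ corresponds to a finite $G$-set. By means of the retraction $G'\to G$, it extends to a finite covering of $Z'_a$. Let $\wh E'$ be the part of this covering over $E'$. Consider the spaces
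\[
\big(\wh Y-\inte\wh E\times N_a\big)\times\{1,\dots,m\}
\qquad\text{and}\qquad
\wh E'\times N_a\times\{1,\dots,m\}.
\]
For $y\in\partial\wh C$, glue the point $(y,v,\pi(y)(j))$ of the first space to the point $(y,v,j)$ of the second. As $\pi$ is locally constant on $\partial\wh C$, this identification is an isomorphism of coverings of $\partial C\times N_a$. So the result is a finite covering of $Y_i$.

Colour the $j$-th copy in the first space by $t^j$, and give the point $(y,v,j)$ of the second space the colour $\gamma_j(v)$. By \eqref{eq:sorted}, the colouring has the form $(y,v)\mapsto\gamma_j(v)$ on both sides of the seam. By \eqref{eq:exp} and \eqref{eq:germ}, all germs of such a colouring occur in the original family near $S_a$. This proves item 1. For item 2, use the given section in the first copy.
\end{proof}

\section{Hyperbolic structure of the closed space}\label{sec:structure}

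We now combine Sections \ref{sec:equivariant} and \ref{sec:closing} to prove Theorem \ref{th:embedding}.

\subsection{The system of flats of the invariant cone}

Let $\Delta_1$, $f$ and $h_1,\dots,h_l$ be as in Propositions \ref{prop:invariant} and \ref{prop:equivariantbalance}. Let $\mr G$ be the family consisting of $f$ and the $\delta h_j$, for $\delta\in\Delta_1$ and $1\leq j\leq l$. Write each member of $\mr G$ as a union of rational cones, called its \emph{cells}. For $f$, use the cones of Proposition \ref{prop:invariant}. For $\delta h_j$, use the translates of a fixed finite presentation of $h_j$.

\begin{lemma}\label{lem:system}
There is a $\Delta_1$-invariant set $\mr F$ of flats, with finitely many orbits, which is a system of flats under inclusion. It contains each flat that is spanned by a face of a cell, or by the intersection of two cells of one member of $\mr G$.
\end{lemma}

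\begin{proof}
The flats in the last sentence form finitely many orbits. Let $\mr F$ be the smallest set that contains them and has the following property: if $D,D'\in\mr F$ lie in a common element of $\mr F$ and $D\cap D'$ is a flat, then $D\cap D'\in\mr F$. Each added flat is the intersection of two elements of larger dimension lying in a third. By Lemma \ref{lem:dynamics}, a flat contains, and is contained in, only finitely many translates of a given flat. By descending induction on the dimension, $\mr F$ has finitely many orbits. The lemma now follows from Lemma \ref{lem:flat}.
\end{proof}

Let $\wt Y$ be the space obtained by gluing the $H_D$, for $D\in\mr F$, along their inclusions. Its strata $S_D$, colourings and germs are defined as in Section \ref{sec:closing}. There is a natural map $\wt Y\to X$, which need not be injective. For $g\in\mr G$, let $\wt g\subset\wt Y$ be the union of the sets $P\cap X$ over the cells $P$ of $g$, where $P\cap X$ is viewed in $H_{\mathrm{span}(P)}$. Each $H_D$ meets only finitely many of these sets, even when $g$ varies. In particular, $\wt g$ is closed.

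\begin{lemma}\label{lem:lift}
Let $g\in\mr G$.
\begin{enumerate}
\item If $\wt g$ is non-empty, then $\pr$ induces a homeomorphism $\wt g\to\RH^n$.
\item The function $\one_{\wt g}$ is a colouring of $\wt Y$.
\item If $y\in S_D$ is generic in $D$, then the germ of $\one_{\wt g}$ at $y$ depends only on $D$ and $T_yg$. It is zero if and only if $y\notin g$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Suppose that two cells $P,P'$ of $g$ share a point of $X$. The two copies of this point are identified in $\wt Y$, since the span of $P\cap P'$ lies in $\mr F$. So $\wt g$ is the image of a continuous section of $\wt Y\to X$ over $g\cap X$. Now apply Lemma \ref{lem:graph}.

2. Let $y\in\wt g\cap S_D$ come from a cell $P$. Let $P'$ be the face of $P$ that contains $y$ in its relative interior. The span of $P'$ lies in $\mr F$, so it contains $D$. Hence $\wt g$ contains a neighbourhood of $y$ in $S_D$. Thus $\wt g\cap S_D$ is open and closed in $S_D$.

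3. The germ is determined by its values at the generic vectors $v$ of the spaces $N_{DD'}$. If $\exp(y,\eps v)\in\wt g$ for small $\eps>0$, then $v\in T_yg$. Conversely, if $v\in T_yg$, then some cell of $g$ contains $y+\eps v$ for all small $\eps>0$. The span of this cell contains $y$ and $v$, hence it contains $D'$. So the point $\exp(y,\eps v)\in H_{D'}$ lies in $\wt g$. The case $D'=D$ gives the last assertion.
\end{proof}

\subsection{Proof of the embedding theorem}

\begin{proof}[Proof of Theorem \ref{th:embedding}]
\emph{Step 1: passing to a quotient.} Consider the non-trivial elements $\delta\in\Delta_1$ with one of the following properties:
\begin{itemize}
\item for some $D\in\mr F$, the flats $D$ and $\delta D$ lie in a common element of $\mr F$;
\item for some member $g=\delta'h_j$ of $\mr G$, the sets $\wt g$ and $\delta\wt g$ meet.
\end{itemize}
They form finitely many conjugacy classes, by Lemma \ref{lem:system} and the freeness of the action on flats. Let $\Delta_0\subset\Delta_1$ be a normal subgroup of finite index that contains none of them.

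Let $\Delta'\subset\Delta_0$ have finite index, and put $\mr P=\Delta'\bs\mr F$. If $D\in\mr F$ represents $a\in\mr P$, then the elements of $\mr F$ below (resp.\ above) $D$ correspond bijectively to the elements of $\mr P$ below (resp.\ above) $a$. So $\mr P$ is a finite system of flats, with $Y_0=\Delta'\bs\wt Y$.

Let $s_1,\dots,s_m$ be the indicator functions of the images in $Y_0$ of the sets $\wt g$, one for each $\Delta'$-orbit in the indexed family $\mr G$. We let $s_1$ correspond to $f$. Distinct members of one orbit have disjoint lifts. By Proposition \ref{prop:equivariantbalance} and Lemma \ref{lem:lift}, the multiset of non-zero germs of the $s_j$ is the same at all generic points of a stratum. Hence so is the number of zero germs. Since germs are locally constant along strata, the family $s_1,\dots,s_m$ is balanced.

Enlarge the given compact set $C$ to a closed metric neighbourhood of the convex core. Let $Y^*$ be its image under $\Delta'\bs\RH^n\cong\Delta'\bs\wt f\subset Y_0$. Form the realizations \eqref{eq:tower}. Proposition \ref{prop:colouring} provides a finite covering $\wh Y\to Y_q$ with a colouring $s$. Define
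\[
M=\{y\in\wh Y\mid s(y)=1\}.
\]
Each germ of $s$ is a germ of the indicator function of a closed set. So $M$ is closed in $\wh Y$, and hence compact.

\emph{Step 2: charts.} Let $y\in\wh Y$ lie over $S_a$. Choose a flat $D\in\mr F$ representing $a$, and a chart $\kappa$ of the stratum near $y$ with values in $H_a=H_D$. Define a map $\psi$ from a neighbourhood of $y$ in $\wh Y$ to $\RH^n$ by
\[
\psi(\exp(y',v))=\pr\big(\exp(\kappa(y'),v)\big),
\]
where the right hand side is computed in the flats of $\mr F$ that contain $D$.

By Lemma \ref{lem:flat}, the group $L_a$ acting on $D$ is a subgroup of $\SO^+(V)$, and it acts trivially on each $N_{DD'}$. A change of $\kappa$ composes $\psi$ with an element of this subgroup, and a change of $D$ composes it with an element of $\Delta'$. By \eqref{eq:exp}, near any other point of its domain, $\psi$ is a map of the same kind centred at that point. Hence any two of the maps $\psi$ differ locally by an element of $\SO^+(V)$.

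Suppose that $y\in M$. The germ $s_y$ is the germ of some $\one_{\wt g}$ at a point $y_0\in\wt g\cap S_D$. Choose a real isometry of $H_D$ that takes $\kappa(y)$ to $y_0$. Together with the identity of $N_a$, it identifies a neighbourhood of $y$ in $M$ with a neighbourhood of $y_0$ in $\wt g$. It also defines an isometry of $\RH^n$, acting trivially on the orthogonal complement of $\pr(D)$. Under these two identifications, $\psi$ becomes $\pr$. By Lemma \ref{lem:lift}, $\psi|_M$ is a local homeomorphism at $y$. Thus $M$ is a closed hyperbolic $n$-manifold, with an atlas whose transition maps lie in $\SO^+(V)$.

\emph{Step 3: the lattice.} The section over $Y^*$ embeds $C$ in a component $M_0$ of $M$. Since the charts near $Y^*$ were never changed, this embedding is locally given by elements of $\SO^+(V)$. The preimage $\wt C\subset\RH^n$ of $C$ is convex with non-empty interior. So the map $\wt C\to M_0$ extends to a universal covering $\RH^n\to M_0$ compatible with the atlas. Its deck group $\Gamma$ is a torsion-free cocompact lattice with $\Delta'\subset\Gamma\subset\SO^+(V)$, and $C$ embeds in $\Gamma\bs\RH^n$.
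\end{proof}

\section{Trace fields}\label{sec:fields}

It remains to deduce Theorem \ref{th:fields} from Theorem \ref{th:embedding}.

\subsection{Gluing along an arithmetic hypersurface}

Let $n\geq4$, let $K\neq\QQ$ be totally real, and let $U$ be an admissible quadratic space over $K$ of dimension $n$. Write $\RR^{n,1}=(U\otimes_K\RR)\oplus\RR e$, where $e$ is a unit normal vector. For a positive element $\lambda\in K$, define
\[
V_\lambda=U\oplus K\sqrt\lambda\,e\subset\RR^{n,1}.
\]
We call $\lambda$ \emph{allowed} if it is totally positive, or if $V_\lambda$ is part of an admissible triple $(F,K,V_\lambda)$ for some subfield $F\subset K$.

\begin{proposition}\label{prop:gluing}
If $\lambda_1,\dots,\lambda_r$ are allowed, then $k=K(\sqrt{\lambda_1},\dots,\sqrt{\lambda_r})$ is the trace field of a closed orientable hyperbolic $n$-manifold whose holonomy lies in $\SO(V_1\otimes_Kk)$.
\end{proposition}

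\begin{proof}
Put $\lambda_0=1$, and let $\lambda$ range over $\lambda_0,\dots,\lambda_r$.

\emph{Step 1: the pieces.} Let $\Delta'$ be a sufficiently small subgroup of finite index in an arithmetic lattice of $\SO(U)$, and put $S=\Delta'\bs\RH^{n-1}$. For each $\lambda$, there is a torsion-free cocompact lattice $\Gamma_\lambda$ with $\Delta'\subset\Gamma_\lambda\subset\SO(V_\lambda)$, such that a two-sided collar of $S$ in $\Delta'\bs\RH^n$ embeds in $\Gamma_\lambda\bs\RH^n$. For totally positive $\lambda$, this follows from Theorem \ref{th:BHW}. Otherwise it follows from Theorem \ref{th:embedding} and Example \ref{ex:hypersurface}. Indeed, the conjugate of $V_\lambda$ under $\sigma$ is then indefinite and that of $U$ is positive definite, so $\sigma(\lambda)<0$. Both theorems allow us to shrink $\Delta'$, so one group serves for all $\lambda$.

Cut $\Gamma_\lambda\bs\RH^n$ along $S$, and let $P$ be a component of the result. The group $\pi_1(P)$ is finitely generated, and it is Zariski dense in $\SO(V_\lambda)$ by \cite[1.7.B]{GPS}. The elements that fix $\sqrt\lambda\,e$ modulo a suitable prime of $K$ therefore form a proper subgroup of finite index containing $\Delta'$. In the corresponding cover of $P$, the boundary consists of a copy of $S$ and at least one other component. Double this cover along all the other components. We obtain a compact connected manifold $P_\lambda$ with totally geodesic boundary $S\sqcup S$.

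The doubling uses reflections in hyperplanes of $V_\lambda$. So $P_\lambda$ has an atlas with transition maps in $\OO(V_\lambda)$. For this atlas, each boundary component has a collar isomorphic to either half of a collar of $S$ in $\Delta'\bs\RH^n$.

\emph{Step 2: the upper bound.} Glue $P_{\lambda_0},\dots,P_{\lambda_r}$ in a cycle, using the identity of $S$. The result is a closed connected hyperbolic manifold with transition maps in $\OO(V_1\otimes_Kk)$. Let $\Gamma$ be the orientation-preserving subgroup of its holonomy group. Then $k(\Gamma)\subset k$.

\emph{Step 3: the lower bound.} For $\delta\in\Delta'$, the numbers $\tr\Ad\delta\in K$ are unbounded, while their images under the other embeddings of $K$ are bounded. So one of them generates $K$, and $K\subset k(\Gamma)$.

Let $\lambda,\lambda'$ be consecutive in the cycle. After conjugation, $\Gamma$ contains Zariski dense subgroups $G\subset\SO(V_\lambda)$ and $G'\subset\SO(V_{\lambda'})$. Identify the adjoint representation with $\bigwedge^2\RR^{n,1}$, and use $K$-bases of $\bigwedge^2U$ and $U\wedge e$. For $\gamma\in G$, the diagonal blocks of $\Ad\gamma$ have entries in $K$, and the other two blocks have entries in $K\sqrt\lambda$. The same holds for $\gamma'\in G'$, with $\lambda'$ in place of $\lambda$. If $\rho$ denotes the reflection in $e^\perp$, it follows that
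\[
\tr\Ad(\gamma\gamma')=\alpha+\beta\sqrt{\lambda\lambda'},\qquad
\tr\Ad(\gamma\rho\gamma'\rho)=\alpha-\beta\sqrt{\lambda\lambda'},
\]
with $\alpha,\beta\in K$. These two traces differ as functions on $\SO(n,1)\times\SO(n,1)$. To see this, take $\gamma'=\gamma^{-1}$, where $\gamma$ moves $e^\perp$ to an ultraparallel hyperplane, so that $\gamma\rho\gamma'\rho$ is a non-trivial translation. By Zariski density, $\beta\neq0$ for some $(\gamma,\gamma')\in G\times G'$. Hence $\sqrt{\lambda\lambda'}\in k(\Gamma)$. As $\lambda_0=1$, we conclude that $k(\Gamma)=k$.
\end{proof}

\subsection{Choice of the quadratic space}

\begin{proof}[Proof of Theorem \ref{th:fields}]
1. The fixed field $F$ of $\sigma$ is not $\QQ$. Choose an admissible triple $(F,K,V)$ of dimension $n$. The space $V$ represents $\lambda$ at every real place, and it has dimension at least five. By the Hasse--Minkowski theorem, it contains a vector of norm $\lambda$. The orthogonal complement $U$ of this vector is admissible over $K$, and $V\cong V_\lambda$. So $\lambda$ is allowed, and Proposition \ref{prop:gluing} applies.

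2. Let $\sigma_1,\dots,\sigma_r$ be the non-trivial automorphisms of $K$, with fixed fields $F_i\neq\QQ$. Choose $t_i\in F_i$ positive, and negative under all other embeddings of $F_i$. Put $K'=K(\sqrt{t_1},\dots,\sqrt{t_r})\subset\RR$. Choose $\alpha\in K'$ negative, and positive under all other real embeddings of $K'$. Then $t=-\mathrm N_{K'/K}(\alpha)$ is positive, and it is negative under all other embeddings of $K$. So the diagonal space
\[
U=\langle1,\dots,1,-t\rangle
\]
of dimension $n$ is admissible over $K$.

The element $\lambda_i=tt_i$ is negative under $\sigma_i$ and positive under all other embeddings of $K$. Since $-t$ is a norm from $K(\sqrt{t_i})$, we have $\langle1,-t_i\rangle\cong\langle-t,tt_i\rangle$ over $K$. Therefore $V_{\lambda_i}\cong\langle1,\dots,1,-t_i\rangle$, and this space is defined and admissible over $F_i$. So every $\lambda_i$ is allowed.

Each $\mu_j$ is the product of some of the $\lambda_i$ and a totally positive element $\nu_j$. Apply Proposition \ref{prop:gluing} to all the $\lambda_i$ and $\nu_j$. The resulting trace field $k$ contains $K$ and each $\sqrt{\mu_j}$. It also contains $\sqrt{\lambda_i}$, so no real embedding of $k$ restricts to $\sigma_i$. The ambient group is the adjoint group of $\SO(V_1\otimes_Kk)$. The underlying form has signature $(n,1)$ at every real place of $k$, so this group is non-compact at every archimedean place.
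\end{proof}

\begin{remark}\label{rem:GF}
The lattices of \cite[Theorem 1.2]{GF} have totally real trace fields, so none of them is commensurable with a lattice of Corollary \ref{cor:main}. Indeed, let $\mathbb T$ be the field of all totally real numbers. Then $\mathbb T(\sqrt{-1})$ contains every CM field and every root of unity, and each real form $\RH^n_\alpha$ in \cite{GF} is defined over $\mathbb T$. By the local models in \cite[\S5.3]{GF}, outside a set of codimension two the charts are related by elements of the unitary lattice and by complex reflections of finite order in its roots. These maps are defined over $\mathbb T(\sqrt{-1})$, so the holonomy is defined over $\mathbb T$.
\end{remark}

\end{document}
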